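# Sum-of-squares lower bounds and polynomial threshold rank for small-set expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally two predictions of the Small-Set Expansion Hypothesis. First, for every ε there is a δ such that no constant degree of the sum-of-squares hierarchy distinguishes graphs having a set of density δ and expansion at most ε from graphs in which all sets of density at most δ have expansion at least 1−ε. The same construction shows that Cheeger's inequality and the $O(\sqrt{\mathrm{OPT}\log k})$ guarantee of Louis and Makarychev for Sparsest $k$-Partitioning are optimal, up to constant factors, at every constant degree. Second, there are small-set expanders on $n$ vertices with $n^{\mathrm{poly}(\varepsilon)}$ eigenvalues above 1−ε. This answers a question of Arora, Barak and Steurer.

## 1. Introduction

A *graph* is a symmetric stochastic matrix, that is, a regular weighted graph. For a set $S$ of vertices, $\mu(S)$ is its density. Its expansion is $\phi(S)=\Pr[v\notin S\mid u\in S]$ for a random edge $(u,v)$.

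Louis and Makarychev [LM] round a semidefinite program to find $(1-\xi)k$ parts of expansion $O_\xi(\sqrt{\mathrm{OPT}\log k})$, where OPT is the optimum for $k$ parts. They note that this is optimal under the Small-Set Expansion Hypothesis (SSEH) [RS10, RST12]. The hypothesis says that for every ε there is a δ for which it is NP-hard to distinguish "some set of density δ has expansion at most ε" from "all such sets have expansion at least 1−ε".

### Previous work

The spectral side of the problem is now settled by Li's sharp higher-order Cheeger inequality [Li]. Recent preprints prove the Unique Games Conjecture [O1] and hardness of uniform sparsest cut within every constant factor [O2]. Neither is known to imply SSEH. Two basic tests of SSEH have also remained open.

*Does constant-degree sum-of-squares (SoS) refute it?* Integrality gaps for expansion problems and unique games are known for the basic SDP and for hierarchies weaker than SoS [KV, RST10, RS09, KS, BGH+]. They rest on the noisy cube or the short code, and constant-degree SoS certifies the small-set expansion of both [BBH+, BBK+]. We know of no earlier ε versus 1−ε gap for small-set expansion even in degree 4.

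*Can a small-set expander have polynomially many large eigenvalues?* Arora, Barak and Steurer [ABS] showed that it has at most $n^{O(\varepsilon)}$ eigenvalues above 1−ε, and asked whether this can be improved. A bound of $n^{o(1)}$ would give an $\exp(n^{o(1)})$-time algorithm. The best construction we know of is the short code [BGH+], which has $\exp((\log n)^{\Theta(1/\log(1/\varepsilon))})$ such eigenvalues.

### Results

A *level-$r$ pseudo-distribution* on assignments $y:X\to\Sigma$ is a linear functional $\tilde{\mathbb E}$ on sums of $2r$-juntas, with $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}P^2\ge0$ for every sum $P$ of $r$-juntas. This is SoS of degree $2r$.

A *pseudo-partition* of an $n$-vertex graph into $k$ parts is a pseudo-distribution on $y:V\to\mathbb Z_k$ satisfying $|y^{-1}(b)|=n/k$ for all $b$ as polynomial constraints. Its *value* is
$$\max_b\ k\,\tilde{\mathbb E}\Pr_{(u,v)}[y(u)=b,\ y(v)\ne b].$$
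For a true partition into equal parts, this is the largest expansion of a part.

Let $\Gamma_\rho(\mu)$ be the probability that two ρ-correlated standard Gaussians both lie in a given half-line of measure μ.

**Theorem 1.** For all $\varepsilon,\gamma\in(0,1)$ and integers $k,r\ge2$, there are arbitrarily large graphs such that:

- (a) there is a level-$r$ pseudo-partition into $k$ parts of value at most $10\varepsilon$;
- (b) every nonempty set $S$, of density μ, has $\phi(S)\ge1-\Gamma_{1-\varepsilon}(\mu)/\mu-\gamma$.

Standard Gaussian estimates show that $1-\Gamma_{1-\varepsilon}(\mu)/\mu$ is at least $1-\mu^{\varepsilon/2}$, and is $\Omega(\min\{1,\sqrt{\varepsilon\log(1/\mu)}\})$ for $\mu\le1/2$. Rescaling ε gives two consequences.

1. **SSEH holds against every constant degree of SoS.** For every ε there is a δ, *independent of the degree*, with the following property. At each degree there are graphs in which all sets of density at most δ have expansion at least 1−ε, while the SoS value for density δ is at most ε.
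2. **The Louis–Makarychev bound is optimal for SoS.** For every $k$, ε and degree, there are graphs with SoS value at most ε in which any $k'\ge2$ disjoint nonempty sets include one of expansion $\Omega(\min\{1,\sqrt{\varepsilon\log k'}\})$. The constant is absolute. The case $k=2$ is the tightness of Cheeger's inequality.

**Theorem 2.** For every sufficiently small $\varepsilon>0$ there is a $\delta=2^{-\mathrm{poly}(1/\varepsilon)}$ with the following property. For infinitely many $n$, some $n$-vertex Cayley graph has at least $n^{\varepsilon^{100}}$ eigenvalues that are at least 1−ε, and all its sets of density at most δ have expansion at least 1−ε.

Thus the bound of [ABS] is tight up to the power of ε. We do not prove SSEH itself, and the degree in Theorem 1 is an arbitrary constant rather than a power of $n$.

Both constructions start from quotients of the noisy cube by random linear codes (Section 2). In Section 3, a dense parity-check matrix makes the top eigenspace hypercontractive, yet SoS still believes in a large subspace of light codewords. Section 4 passes to a symmetric power, which makes δ independent of the degree. Section 5 proves Theorem 2 using a sparse parity-check matrix.

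## 2. Graphs from codes

We identify binary vectors with their supports. Let $C=\ker H\subseteq\mathbb F_2^m$, and let $C_T$ be the subcode supported in $T$. The vector $Hx$ is the *syndrome* of $x$.

The graph $G(C,\tau)$ has vertex set $V=\mathbb F_2^m/C^\perp$. A step adds a vector with independent Bernoulli$(\tau/2)$ entries. The eigenfunctions are $\chi_c(v)=(-1)^{\langle c,v\rangle}$ for $c\in C$, with eigenvalues $(1-\tau)^{|c|}$.

Define
$$\Lambda(W)=\max\sum_{a+b+c=0}f_1(a)f_2(b)f_3(c),$$
where $f_1,f_2,f_3$ are nonnegative $\ell_2$-unit vectors indexed by the codewords of weight at most $W$.

**Lemma 3.** If $f$ is a combination of characters of weight at most $W/2$, then $\|f\|_4^2\le\Lambda(W)\|f\|_2^2$. Moreover, every nonempty $S$ satisfies
$$1-\phi(S)\le e^{-\tau W/2}+\Lambda(W)\sqrt{\mu(S)}.$$

*Proof.* Fourier expansion gives $\|f^2\|_2^2=\mathbb E[f\cdot f\cdot f^2]\le\Lambda(W)\|f\|_2^2\|f^2\|_2$, which is the first claim. Now let $f$ be the part of $1_S$ of weight at most $W/2$. Then $\|f\|_2^2=\langle 1_S,f\rangle\le\mu(S)^{3/4}\|f\|_4$, so $\|f\|_2^2\le\Lambda(W)\mu(S)^{3/2}$. All other eigenvalues are at most $e^{-\tau W/2}$. ∎

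The next lemma is the centroid argument used to prove rapid decay for groups [Sa].

**Lemma 4.** Suppose each vector $a$ has a list $L(a)$ of at most $\ell$ vectors. Consider the triples that can be written as
$$(a,b,c)=(x+y,\ y+z,\ z+x),\qquad x\in L(a),\ y\in L(b),\ z\in L(c).$$
For nonnegative unit vectors $f_1,f_2,f_3$, the sum of $f_1(a)f_2(b)f_3(c)$ over these triples is at most $\ell^{3/2}$.

*Proof.* Put $F_i(x,y)=f_i(x+y)\,1[x\in L(x+y)]$. The sum is at most $\operatorname{tr}(F_1F_2F_3)$, and each $F_i$ has Frobenius norm at most $\sqrt\ell$. ∎

Every zero-sum triple of codewords has the *canonical split* $x=a\cap c$, $y=a\cap b$, $z=b\cap c$. These three disjoint sets have a common syndrome, which we call the *syndrome of the triple*.

## 3. A hypercontractive graph with a sparse pseudo-set

Write $x_J=\prod_{v\in J}x_v$. In Sections 3 and 4, $o(1)$ refers to $m\to\infty$ with all other parameters fixed.

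**Proposition 5.** Fix $\varepsilon\in(0,1)$ and an integer $s_0\ge1$. There is a function $B(\cdot)$ such that the following holds for every power of two $K\ge4^{s_0}$. There is a sequence of graphs $G=G(C,\tau)$ with $m\to\infty$ and all entries $o(1)$. Each has a level-$s_0$ pseudo-distribution on $x\in\{0,1\}^V$ and a class of *generic* tuples of vertices, such that:

1. For each fixed $\lambda>0$ and all large $m$, every $f$ in the span of the eigenfunctions with eigenvalue at least λ has $\|f\|_4\le B(\lambda)\|f\|_2$.
2. $\mathbb E_{(u,v)\sim G}\,\tilde{\mathbb E}\,x_ux_v\ge(1-\varepsilon)/K$.
3. Generic tuples have distinct entries, and stay generic when entries are permuted or deleted. For fixed $N$, a uniform $N$-tuple is generic with probability $1-o(1)$.
4. If $J$ is generic, $\deg Q\le s$ and $2s+|J|\le s_0$, then
$$\tilde{\mathbb E}[Q^2x_J]\le(1+\varepsilon)\,4^{s|J|}K^{2s-|J|}\,\tilde{\mathbb E}Q^2.$$

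It is essential that $B$ does not depend on $K$.

### 3.1 The code

Put $t=3s_0$. Choose $\eta>0$ sufficiently small in terms of $K,s_0,\varepsilon$, and then an integer κ sufficiently large. Set
$$w=20t2^t\kappa,\qquad \tau=\varepsilon/w.$$
Let $m$ be a large power of two, and let $H$ be a uniformly random matrix with $\kappa\log_2m$ rows and $m$ columns.

Call $u\in\mathbb F_2^m$ *unbiased* if $|\mathbb E_i(-1)^{u_i}|\le m^{-0.45}$. With probability $1-o(1)$, both of the following hold.

- **(H1)** $\dim C_T\le|T|/\kappa$ whenever $|T|\le M(m)$, for some $M(m)\to\infty$.
- **(H2)** Every nontrivial combination of rows of $H$ is unbiased.

For (H1), fix $u$ and put $j=\lfloor u/\kappa\rfloor+1$. The probability that some $u$-set supports $j$ independent codewords is at most $m^u2^{uj}m^{-\kappa j}=O_u(1/m)$. So any sufficiently slowly growing $M(m)$ works. Property (H2) follows from Hoeffding's inequality. Fix such an $H$. Every entry of $G$ is at most $m^\kappa(1-\tau/2)^m=o(1)$.

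Call a vertex of $V$ *generic* if all its representatives are unbiased. Call a tuple generic if all its nonempty subsums are. Hoeffding's inequality and a union bound give item 3.

We need one consequence of (H2).

- **(H3)** Exclude any set of at most $4w$ coordinates, and let $5\kappa\le j\le2w$. A uniform $j$-subset of the remaining coordinates has any prescribed syndrome with probability $(1+o(1))m^{-\kappa}$. Given its syndrome, its inner product with a representative of any fixed generic vertex is $o(1)$-close to uniform.

To see this, first sample $j\ge3\kappa$ coordinates independently. By Fourier inversion, each syndrome has probability $m^{-\kappa}\pm m^{-0.4j}$. If $j\ge5\kappa$, the event that two samples coincide and the syndrome is as prescribed has probability $O(m^{-1-\kappa})$, because the equal pair cancels and at least $3\kappa$ samples remain. This proves the first claim. For the second, append the representative to $H$ as one more row and repeat the argument.

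### 3.2 Hypercontractivity

**Lemma 6.** For each fixed integer $W$ and all large $m$, $\Lambda(W)\le3\cdot2^{8W/\kappa}$.

An eigenvalue at least λ corresponds to weight at most $\tau^{-1}\ln(1/\lambda)$, and $\tau\kappa$ depends only on ε and $s_0$. So Lemmas 3 and 6 give item 1.

*Proof.* For a syndrome σ, let $F_{i,\sigma}(x,y)=f_i(x+y)$ if $x\cap y=\emptyset$ and $Hx=\sigma$, and let it be zero otherwise. The triples with syndrome σ contribute at most $\prod_i\|F_{i,\sigma}\|_F$. Also $\sum_\sigma\|F_{i,\sigma}\|_F^2\le2^W$.

Call σ *important* if $\|F_{1,\sigma}\|_F>2^{-W}$. By Cauchy–Schwarz, the other syndromes contribute at most 1 in total. There are at most $8^W$ important syndromes. For each, choose a vector of weight at most $W$ with that syndrome, and let $T_0$ be the union of these vectors.

Start with $T=T_0$. As long as some set $S$ disjoint from $T$ satisfies $|S|\le W$ and
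$$\dim C_{T\cup S}-\dim C_T>2|S|/\kappa,$$
add $S$ to $T$. Throughout, $\dim C_T\ge2(|T|-|T_0|)/\kappa$. So (H1) keeps $|T|\le2|T_0|$, and the process stops.

Let $a$ be a codeword of weight at most $W$, and let $x\subseteq a$ have an important syndrome. Then $x$ agrees outside $T$ with a word of $C_{T\cup a}$. Hence $x\setminus T$ has at most $2^{2W/\kappa}$ possible values.

Now consider the matroid on $T$ formed by the coordinate functionals of $C_T$. For $S\subseteq T$,
$$\operatorname{rank}(T)-\operatorname{rank}(T\setminus S)=\dim C_S\le|S|/\kappa.$$
By Edmonds' base packing theorem [E], this condition gives κ disjoint bases $I_1,\dots,I_\kappa$. A triple has $|a\cup b\cup c|\le3W/2$, so it meets at least half of these bases in at most $3W/\kappa$ coordinates. Fix a base $I$ for which the triples with this property carry at least half of the contribution of important syndromes.

Projection to the coordinates $I\cup([m]\setminus T)$ is injective on $C$. After projection, each word in these triples has at most $2^{3W/\kappa}2^{2W/\kappa}$ possible parts in their canonical splits. Lemma 4 gives $\Lambda(W)\le1+2\cdot2^{7.5W/\kappa}$. ∎

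### 3.3 Local distributions

All matrices in this subsection have $m$ rows and at most $t$ columns in total. The *support* of a matrix is its set of nonzero rows.

Under the law $\mathsf P$, rows are independent. Each is uniformly random with probability $\theta=w/m$, and zero otherwise. This law is invariant under invertible column operations and consistent under deleting columns.

Put $\xi=2^{-t-1}$. A matrix $A$ is *balanced* if $|A\alpha|=(1\pm\xi)w/2$ for all $\alpha\ne0$. It is *good* if also $HA=0$. The matrix with no columns is good.

**(F1)** *A balanced matrix has support of size at most $2w$, and each nonzero row vector occurs in it at least $10t\kappa$ times.*

Indeed, with $j$ columns the support has size $2^{1-j}\sum_\alpha|A\alpha|=(1\pm\xi)(1-2^{-j})w$. A row $z\ne0$ occurs
$$-2^{1-j}\sum_\alpha(-1)^{\langle z,\alpha\rangle}|A\alpha|\ \ge\ (2^{-j}-\xi)w$$
times.

**(F2)** *If $A$ is balanced, then $\mathsf P[(A,Y)\text{ is unbalanced}\mid A]\le\eta$.*

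Let $A$ have $j$ columns. Given $A$, a combination of columns that involves $Y$ has independent entries. Its expected weight is $\frac12|\operatorname{supp}A|+2^{-j}w/2+o(1)$. This lies within $(1-2^{-j})\xi w/2+o(1)$ of $w/2$, and the variance is at most $w$. Chebyshev's inequality bounds the failure probability by $O_t(1/w)$, which is at most η by the choice of κ.

The *profile* of $Y$ over $A$ consists of the rows of $Y$ on $\operatorname{supp}A$, together with the multiplicity of each nonzero row vector of $Y$ outside $\operatorname{supp}A$. It determines whether $(A,Y)$ is balanced. Call it *ample* if all these multiplicities are at least $5\kappa$ and their sum is at most $2w$. By (F1), balanced extensions have ample profiles.

**(F3)** *Let $A$ be balanced and let $Y$ have $j$ columns. Given $A$ and an ample profile, $HY=0$ has probability $(1+o(1))m^{-\kappa j}$. Given also $HY=0$, the sign $\prod_i\chi_{Y_i}(u_i)$ has mean $o(1)$ whenever some $u_i$ is generic.*

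To prove this, expose the positions of the rows that are not unit vectors. Then expose the positions of each unit vector in turn, leaving an index with generic $u_i$ for last. The $i$th unit vector affects only column $i$, so (H3) applies at each of these steps.

Let π be $\mathsf P$ on $t$ columns conditioned on being good. We also write π for its marginals. For a matrix with $j$ columns, put
$$\nu(A)=m^{\kappa j}\,\mathsf P(A)\,1[A\text{ good}].$$
By (F2) and (F3), $\sum_Y\nu(A,Y)=(1\pm2\eta)\nu(A)$. Therefore
$$\pi(A)=(1\pm5\eta)\nu(A)\quad\text{for every }A. \tag{1}$$
Together with the second part of (F3), this gives, for every good $A$,
$$\Big|\mathbb E_\pi\Big[\prod_i\chi_{Y_i}(u_i)\,\Big|\,A\Big]\Big|\le10\eta\quad\text{if some }u_i\text{ is generic}. \tag{2}$$

**Lemma 7.** Let $X$ and $Y$ each have $j\ge1$ columns. For every real function $p$,
$$\mathbb E_\pi[p(A,X)p(A,Y)]\ge-10\eta\,\mathbb E_\pi[p(A,X)^2].$$

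*Proof.* We compare π with a positive semidefinite kernel. Let $d$ be the number of columns of $(A,X,Y)$, and put $S_X=\operatorname{supp}X\setminus\operatorname{supp}A$. For fixed $A$,
$$\mathsf P(X,Y\mid A)\propto\zeta^{|S_X\cup S_Y|},\qquad \zeta=\frac{\theta2^{-d}}{1-\theta+\theta2^{-d}}=O(1/m).$$
Obtain $Z$ from $S_X\cap S_Y$ by dropping each element independently with probability ζ. Then
$$\mathsf P(X,Y,Z\mid A)\propto(1/\zeta-1)^{|Z|}\cdot\zeta^{|S_X|}1[Z\subseteq S_X]\cdot\zeta^{|S_Y|}1[Z\subseteq S_Y].$$
So $X$ and $Y$ are independent and identically distributed given $(A,Z)$.

Call $X$ *rich* if $(A,X)$ is good and each nonzero row vector of $X$ occurs at least $10t\kappa$ times outside $\operatorname{supp}A\cup Z$. Define
$$\mathcal K(A,X,Y)=m^{\kappa d}\,\mathsf P(A,X,Y)\,\Pr_Z[X\text{ and }Y\text{ are rich}].$$
By conditional independence, $\mathcal K(A,\cdot,\cdot)$ is positive semidefinite. If $(A,X,Y)$ is balanced, then $\mathcal K=\nu$: apply (F1) to the rows $(0,z,0)$ and $(0,0,z)$, which lie outside $Z$. Otherwise $\nu=0$.

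Fix a good $(A,X)$. If $Y$ is rich, then one of two events occurs.

- At least $5t\kappa$ elements were dropped. This has probability at most $2^{2w}\zeta^{5t\kappa}=o(m^{-\kappa j})$.
- The profile of $Y$ over $(A,X)$ is ample, and $HY=0$.

By (F2) and (F3), the probability that the second event occurs and $(A,X,Y)$ is unbalanced is at most $(1+o(1))\eta m^{-\kappa j}$. Thus $\sum_Y|\mathcal K-\nu|(A,X,Y)\le2\eta\,\nu(A,X)$. By (1),
$$\sum_Y|\mathcal K-\pi|(A,X,Y)\le10\eta\,\pi(A,X).$$
Both kernels are symmetric in $X,Y$, and both vanish unless $(A,X)$ is good. The lemma follows from $|pp'|\le(p^2+p'^2)/2$. ∎

### 3.4 The pseudo-distribution

Let $E$ be a binary vector space with $K$ elements. We define a pseudo-expectation for a linear map $\Phi:E\to C$.

Let $\mathcal L_j$ be the span of the real functions on $\operatorname{Hom}(E,C)$ that depend only on $\Phi|_U$ for some subspace $U$ of dimension at most $j$. If $\dim U\le t$, give $\Phi|_U$ the law π in any basis of $U$. These laws do not depend on the basis, and they are consistent under restriction.

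They define a linear functional $\tilde{\mathbb E}$ on $\mathcal L_t$. To see that it is well defined, note that each character of $\operatorname{Hom}(E,C)$ depends on a unique minimal subspace of $E$. A function of $\Phi|_U$ involves only characters whose subspace lies in $U$. So we may define $\tilde{\mathbb E}$ on characters and extend linearly.

For $s\le s_0$ and $P\in\mathcal L_s$, define the positive semidefinite quadratic form
$$\mathcal N(P)=\min\Big\{\sum_{\dim U=2s}\tilde{\mathbb E}p_U^2\ :\ P=\sum_{\dim U=2s}p_U,\quad p_U\text{ depends only on }\Phi|_U\Big\}.$$
There are at most $K^{2s}$ such subspaces $U$.

**Lemma 8.** For $P\in\mathcal L_s$, $\ \tilde{\mathbb E}P^2\ge(1-10\eta K^{2s})\,\mathcal N(P)\ge0$.

*Proof.* The quadratic form $\tilde{\mathbb E}P^2-(1-10\eta K^{2s})\mathcal N(P)$ is invariant under $GL(E)$. This group permutes the characters, which form an orthonormal basis of $\mathcal L_s$.

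Suppose the form has a negative eigenspace. The projection onto it commutes with $GL(E)$, and some character has a nonzero projection $P$. That character depends only on some $s$-dimensional subspace $U_0$. Hence $P$ is invariant under the group $\mathcal G$ of automorphisms fixing $U_0$ pointwise. It therefore suffices to prove the inequality for such $P$.

Write $P=\sum_Up_U$, using only the $2s$-dimensional subspaces that contain $U_0$. By averaging over $\mathcal G$, we may assume that $p_{gU}(\Phi)=p_U(\Phi g)$ for all $g\in\mathcal G$.

For $U\ne U'$, some $g\in\mathcal G$ fixes $U\cap U'$ pointwise and maps $U$ to $U'$. Also $\dim(U+U')\le3s\le t$. So Lemma 7 applies, with $A$ representing $\Phi|_{U\cap U'}$, and gives $\tilde{\mathbb E}p_Up_{U'}\ge-10\eta\tilde{\mathbb E}p_U^2$. Summing over all pairs gives
$$\tilde{\mathbb E}P^2\ge(1-10\eta K^{2s})\sum_U\tilde{\mathbb E}p_U^2\ge(1-10\eta K^{2s})\mathcal N(P).\qquad∎$$

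Now put
$$x_v=1[\langle v,\Phi\alpha\rangle=0\text{ for all }\alpha\in E]=\frac1K\sum_{\alpha\in E}\chi_{\Phi\alpha}(v).$$
These are Boolean functions in $\mathcal L_1$. So Lemma 8 gives a level-$s_0$ pseudo-distribution on $x$.

The local laws are supported on injective maps whose values have weight at most $w$. Hence
$$\mathbb E_{(u,v)\sim G}\tilde{\mathbb E}x_ux_v=K^{-2}\sum_\alpha\tilde{\mathbb E}(1-\tau)^{|\Phi\alpha|}\ge(1-\varepsilon)/K.$$
This is item 2.

For item 4, write $Q=\sum_Uq_U$ attaining $\mathcal N(Q)$. The form $P\mapsto\tilde{\mathbb E}(Px_J)^2$ is positive semidefinite on $\mathcal L_{2s}$, so
$$\tilde{\mathbb E}[Q^2x_J]\le K^{2s}\sum_U\tilde{\mathbb E}[q_U^2x_J].$$
Expand $x_J$ as the average of $\prod_{v\in J}\chi_{\Phi\alpha_v}(v)$ over $(\alpha_v)\in E^J$. Exactly $4^{s|J|}$ terms have all $\alpha_v\in U$.

For any other term, extend a basis of $U$ to a basis of $U+\operatorname{span}(\alpha_v)$. Each new column is paired with a nonempty subsum of $J$, which is generic. By (2), the conditional mean of this term given $\Phi|_U$ is at most $10\eta$ in absolute value. Thus
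$$\tilde{\mathbb E}[Q^2x_J]\le K^{2s}\big(4^{s|J|}K^{-|J|}+10\eta\big)\mathcal N(Q).$$
Lemma 8 and the choice of η give item 4. This proves Proposition 5. ∎

## 4. Proof of Theorem 1

We use a symmetric power, following the reductions of [RS10, RST12]. In those reductions, a tuple of $N$ vertices selects an entry lying in the planted set. That rule has degree growing with $N$, which we cannot afford. We replace it with a rule whose degree is independent of $N$.

Put $s=r(4r+2)$ and $s_0=5rs$, and take $B$ from Proposition 5. We choose $N$ next, then $K$, and finally $m$.

Let $\rho=1-\varepsilon$ and $\Omega=V\times\mathbb Z_k$. Let $G$ act on the first factor of Ω. Let $R_\beta$ be the operator that keeps a point of Ω with probability β and otherwise resamples it uniformly.

The final graph has vertex set $\Omega^N$. A step applies $R_{\rho^2}G$ independently to each coordinate and then permutes the coordinates uniformly at random. The two operations are symmetric and commute, so this defines a graph.

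### 4.1 All sets expand

We use three standard facts. Let $\mathcal H\subseteq L^2(\Omega)$ be a space of mean-zero functions satisfying $\|h\|_4\le B_0\|h\|_2$. Let $Q$ be a multilinear polynomial of degree at most $d$ in $N$ independent copies of an orthonormal basis of $\mathcal H$. Here multilinear means that each monomial uses each copy at most once.

- **Hypercontractivity** [MOO, §3]. $\|Q\|_4\le(4B_0)^d\|Q\|_2$.
- **Invariance** [MOO, §3]. Suppose $\|Q\|_2\le1$ and every coordinate has influence at most ι. Replacing the basis variables by independent Gaussians changes $\mathbb E\operatorname{dist}(Q,[0,1])^2$ by an amount that tends to zero with ι. The rate depends only on $B_0$ and $d$.
- **Borell's theorem** [Bo]. A $[0,1]$-valued function on Gaussian space with mean μ has noise stability at most $\Gamma_\rho(\mu)$.

Let $S\subseteq\Omega^N$ have density μ. Let Sym denote averaging over permutations, and put
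$$F=(R_{\sqrt\rho}\,G^{1/2})^{\otimes N}\operatorname{Sym}1_S.$$
The operator $G^{1/2}=G(C,1-\sqrt{1-\tau})$ is stochastic. So $F$ is symmetric, $[0,1]$-valued and of mean μ, and
$$\mu\,(1-\phi(S))=\langle F,R_\rho^{\otimes N}F\rangle.$$

Given $\lambda\in(0,1)$, let $\mathcal H$ consist of the mean-zero functions on Ω in the eigenspaces of $G$ with eigenvalue at least λ. We may take $B_0=k^{1/4}B(\lambda)$. Choose $d$ with $\rho^d\le\lambda$. Let Π be the projection onto the multilinear polynomials of degree at most $d$ over $\mathcal H$, and put $Q=\Pi F$. The smoothing in the definition of $F$ gives $\|F-Q\|_2^2\le\lambda\mu$.

*Very small sets.* By Hölder's inequality and hypercontractivity,
$$\|Q\|_2^2\le\|\Pi1_S\|_2^2\le(4B_0)^{2d}\mu^{3/2}.$$
Take $\lambda=\gamma/2$. Then $\phi(S)\ge1-\gamma$ for all $\mu\le\mu_0$, where $\mu_0>0$ is independent of $N$ and $K$.

*The remaining sets.* By symmetry, every influence of $Q$ is at most $d/N$. So for large $N$, the Gaussian version of $Q$ is within $\sqrt{2\lambda}$ in $L^2$ of a $[0,1]$-valued function. It has the same mean and noise stability as $Q$. Since $\Gamma_\rho$ is 2-Lipschitz, Borell's theorem gives
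$$\mu\,(1-\phi(S))\le\Gamma_\rho(\mu)+O(\sqrt\lambda).$$
Use this with a second value of λ, small enough that the error is at most $\gamma\mu_0$. This proves (b), with an $N$ that does not depend on $K$ or $m$.

### 4.2 Selecting an entry in low degree

Define a polynomial ψ of degree $2r$ by
$$\psi(2s\sin^2\vartheta)=\frac{\sin((4r+1)\vartheta)}{(4r+1)\sin\vartheta}.$$
Since $(4r+1)^2\ge4s$,
$$\psi(0)=1,\qquad \psi(z)^2\le\frac1{2z}\quad\text{for }0<z\le2s.$$
This is the familiar square-root saving in the approximate degree of OR [NS].

For a generic tuple $\mathbf u\in V^N$ and $i\in[N]$, put
$$p_{\mathbf u,i}=(1-\varepsilon)\,x_{u_i}\,\psi\Big(\sum_{j\ne i}x_{u_j}\Big)^2.$$
For other tuples put $p_{\mathbf u,i}=0$. In both cases put $p_{\mathbf u,\perp}=1-\sum_ip_{\mathbf u,i}$.

All these polynomials have degree at most $4r+1$. On Boolean inputs, each $p_{\mathbf u,i}$ is the square of a polynomial of degree at most $2r+1$. Moreover,
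$$p_{\mathbf u,\perp}\ge\varepsilon\quad\text{whenever }\sum_jx_{u_j}\le2s. \tag{3}$$

Let $\mathbb E_p$ be the formal expectation in which each tuple independently receives a label in $[N]\cup\{\perp\}$ with weights $p_{\mathbf u,\cdot}$. These weights sum to one, but may be negative.

**Lemma 9.** For large $K$, the functional $\tilde{\mathbb E}\,\mathbb E_p$ is a level-$r$ pseudo-distribution on labelings of $V^N$.

*Proof.* For one tuple, any weights that sum to one satisfy
$$\mathbb E_p[FF']=\mathbb E_pF\cdot\mathbb E_pF'+\sum_{i<j}p_ip_j\,(F(i)-F(j))(F'(i)-F'(j)).$$
Let $P$ be a sum of $r$-juntas, and apply this identity to $\mathbb E_pP^2$ at every tuple. A term with differences at $j$ tuples vanishes unless $j\le r$. In that case it is a product of $2j$ weights and the square of a polynomial of degree at most $r-j$ in the weights. At most $j$ of the $2j$ weights carry the label ⊥.

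Absorb the other weights into the square. The term becomes $hQ^2$, where
$$\deg Q\le(r-j)(4r+1)+2j(2r+1)\le s,$$
and $h$ is a product of at most $r$ factors $p_{\mathbf u,\perp}$ with $\mathbf u$ generic. We show that $\tilde{\mathbb E}[hQ^2]\ge0$.

Among the vertices appearing in these tuples, let $\mathcal D$ be the family of sets that meet each tuple in at most $2s$ vertices. It is closed under taking subsets. By (3), $h\ge\varepsilon^r$ on the indicator vectors of sets in $\mathcal D$.

By Möbius inversion, some polynomial $q$ using only the monomials $x_I$ with $I\in\mathcal D$ agrees with $\sqrt{h-\varepsilon^r}$ on $\mathcal D$. Its degree is at most $2rs$. The multilinear form of $h-\varepsilon^r-q^2$ vanishes on $\mathcal D$, so
$$h=\varepsilon^r+q^2+\sum_{I\notin\mathcal D,\ |I|\le4rs}c_Ix_I,\qquad \sum_I|c_I|=O_{N,r}(1).$$

Each such $I$ contains a generic set $J$ of size $2s+1$. Both $x_I$ and $x_J-x_I$ are their own squares, and $s+4rs\le s_0$. So Proposition 5(4) gives
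$$0\le\tilde{\mathbb E}[Q^2x_I]\le\tilde{\mathbb E}[Q^2x_J]\le O_r(1/K)\,\tilde{\mathbb E}Q^2.$$
Hence $\tilde{\mathbb E}[hQ^2]\ge(\varepsilon^r-O_{N,r}(1/K))\,\tilde{\mathbb E}Q^2\ge0$. ∎

### 4.3 The pseudo-partition

Take the product of $L$ independent copies of this pseudo-distribution. It still has level $r$, because tensor products of positive semidefinite forms are positive semidefinite.

As in correlated sampling, let $i(\mathbf u)$ be the first label of $\mathbf u$ other than ⊥, or 1 if there is none. Assign the vertex $(\mathbf u,\mathbf a)\in V^N\times\mathbb Z_k^N$ to the part $a_{i(\mathbf u)}$.

The part of a vertex depends on the labels of a single tuple, so the level remains $r$. For every labeling, each part has density exactly $1/k$. Shifting all entries of $\mathbf a$ by a constant shows that all parts have the same boundary. The value is therefore the pseudo-probability that a random edge is cut.

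Fix an edge, and let $\mathbf u,\mathbf v$ be its two tuples, with coordinates matched through the permutation. The two tuples at its endpoints are distinct with probability $1-o(1)$. Since $r\ge2$, their labels have a true joint distribution.

Put $\alpha=N/K$. By Proposition 5(4) with $s=0$, in one copy each tuple gets a label other than ⊥ with probability at most
$$(1-\varepsilon^2)N/K+O_{N,r}(K^{-2})\le\alpha.$$
Let $\beta\le\alpha$ be the probability that, in one copy, both tuples select the same coordinate and that coordinate was not resampled.

The product $p_{\mathbf u,i}p_{\mathbf v,i}$ equals $(1-\varepsilon)^2x_{u_i}x_{v_i}$ plus monomials containing both $x_{u_i}$ and a variable from another coordinate. Different coordinates are independent, so these monomials contribute $O_{N,r}(K^{-2})+o(1)$ on average. Each coordinate escapes resampling with probability $(1-\varepsilon)^2$. By Proposition 5(2), for large $K$ and $m$,
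$$\mathbb E\beta\ge(1-\varepsilon)^5\alpha-O_{N,r}(K^{-2})-o(1)>(1-5\varepsilon)\alpha.$$

In one copy, both labels are ⊥ with probability at least $1-2\alpha+\beta$. So the edge is uncut with probability at least
$$\sum_{j<L}(1-2\alpha+\beta)^j\beta\ \ge\ \frac{\beta}{2\alpha-\beta}-(1-\alpha)^L\ \ge\ \frac{2\beta}{\alpha}-1-(1-\alpha)^L.$$
For large $L$, the average over edges is at least $1-10\varepsilon$. This proves (a) and Theorem 1. ∎

## 5. Proof of Theorem 2

Lemma 6 needs $W$ to be tiny compared with $m$. For polynomially many eigenvalues we need $W=\Omega(m)$, so we switch to a sparse parity-check matrix. Its advantage is that every check in the syndrome of a triple is adjacent to all three words.

Let $D=\lceil\varepsilon^{-2}\rceil$, which is large, and let κ be any large integer. Put
$$W=D\kappa,\qquad M=D^6\kappa,\qquad R=4D^{24}\kappa,\qquad m=\lfloor D^{47.8}\rfloor\kappa.$$
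Each of the $m$ coordinates sends four independent edges to uniformly random checks in $[R]$. Let $H$ be the incidence matrix modulo 2, and let $C=\ker H$. Write $N(S)$ for the set of checks adjacent to $S$.

A partition of $S\subseteq[m]$ is *fine* if all its blocks have size at most κ. A check is *loose* for this partition if it receives exactly one edge from $S$, or exactly two edges from $S$ that come from different blocks.

### 5.1 Properties of the code

**Lemma 10.** With positive probability, every fine partition of every set $S$ with $|S|\le M$ has at least $|S|/200$ loose checks.

*Proof.* Let $u=|S|$, $v=\min(u,\kappa)$ and $q=(4v/R)^{1/2}$. Merging blocks creates no loose checks, so we may assume there are at most $1+2u/\kappa$ blocks. There are then at most $(3em/v)^u$ choices of the set and its partition.

Reveal the $4u$ edges in order. An edge scores 2 if it hits a check already hit by its own block. It scores $3/2$ if it hits any other previously hit check, and 0 otherwise. The first two cases have conditional probabilities at most $q^2$ and $4u/R\le q^{3/2}$ respectively. So $\mathbb E\,q^{-\text{total score}}\le3^{4u}$.

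A check that is not loose collects a score at least equal to its number of edges from $S$. If fewer than $u/200$ checks are loose, the total score is therefore at least $3.99u$. The failure probability is at most
$$\sum_{u\ge1}\Big(243e\,\frac mv\,\Big(\frac{4v}R\Big)^{1.995}\Big)^u.$$
The base increases with $v$, and at $v=\kappa$ it is $O(D^{-0.08})$. So the sum is less than 1. ∎

Fix such a code.

**Lemma 11.** $C$ has at least $2^\kappa$ words of weight at most $D^{1/3}\kappa$.

*Proof.* We use a Kikuchi graph, as in [GKM]. By Lemma 10, no column $H_i$ is zero, so each has weight 2 or 4. Put
$$\ell=\lceil D^{1/4}\rceil\kappa,\qquad h=\lceil\ell\log_2(eR/\ell)\rceil=O(D^{1/4}\log D)\,\kappa.$$
Join two $\ell$-subsets of $[R]$ by an edge labeled $i$ if their sum is $H_i$. This graph has at most $2^h$ vertices. Its average degree is at least $m(\ell/R)^2=\Omega(D^{0.3}\kappa)$. So it has a subgraph of minimum degree at least $5h$.

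The edges at a vertex have distinct labels. From a fixed vertex of the subgraph there are therefore at least $(4h)^h$ walks of length $h$ with distinct labels. They give at least $4^h$ distinct label sets. The syndrome of a label set is determined by the endpoint of its walk, so some $2^h$ of these sets have the same syndrome. Adding one of them to each gives $2^h$ codewords of weight at most $2h$. ∎

**Lemma 12.** Let $U\subseteq\mathbb F_2^m$ be a subspace supported on $u$ coordinates. It has a subspace $U'$ of codimension at most $u/\kappa$ whose support has a fine partition in which every loose check lies in $\bigcup_{x\in U}\operatorname{supp}(Hx)$.

*Proof.* Group the coordinates of the support by the nonzero functional they induce on the subspace. While some group has more than κ coordinates, pass to the kernel of its functional and regroup. Each step removes more than κ coordinates from the support.

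At the end, the groups form a fine partition. The functional of a loose check is a single nonzero functional or a sum of two distinct ones. In both cases it is nonzero. ∎

Lemmas 10 and 12, applied to $U=C_T$, give
$$\dim C_T\le|T|/\kappa\qquad\text{whenever }|T|\le M. \tag{4}$$

### 5.2 Hypercontractivity

**Lemma 13.** $\Lambda(W)\le2^{2D^6}$.

*Proof.* Let $f_1,f_2,f_3$ attain $\Lambda=\Lambda(W)$.

*Step 1: most triples have a small syndrome outside a fixed set.* Put
$$p_i(j)=\sum_{a:\ j\in N(a)}f_i(a)^2,$$
so that $\sum_jp_i(j)\le4W$. Let $J=\{j:p_1(j)>D^{-9/2}\}$. Then $|J|\le4D^{11/2}\kappa$.

If $j$ lies in the syndrome σ of a triple, then $j$ is adjacent to all three words. Apply the definition of Λ to the restrictions of $f_1,f_2,f_3$ to the words adjacent to $j$. Summing over $j\notin J$ gives
$$\sum_{a+b+c=0}f_1(a)f_2(b)f_3(c)\,|\sigma\setminus J|\ \le\ \Lambda\sum_{j\notin J}\sqrt{p_1(j)p_2(j)p_3(j)}\ \le\ 4WD^{-9/4}\Lambda.$$
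Put $\Delta=8D^{-5/4}\kappa$. By Markov's inequality, the triples with $|\sigma\setminus J|\le\Delta$ contribute at least $\Lambda/2$.

*Step 2: restore expansion outside $J$.* Start with $T=\emptyset$. Suppose some set $S$ disjoint from $T$, with $|S|\le W$, has a fine partition with fewer than $|S|/400$ loose checks outside $J\cup N(T)$. Add $S$ and its blocks to $T$, and repeat.

A loose check of $T$ is loose for the first added set that touches it. So $T$ always has at most $|J|+|T|/400$ loose checks. Since $400|J|+W\le M$, Lemma 10 keeps $|T|\le400|J|$ throughout.

When the process stops, put $J^*=J\cup N(T)$. We then have:

(∗) Every fine partition of a set $S\subseteq[m]\setminus T$ with $|S|\le W$ has at least $|S|/400$ loose checks outside $J^*$.

Write $|x|_*=|x\setminus T|$ and $\|\sigma\|_*=|\sigma\setminus J^*|$. The syndromes $Hx$ and $H(x\setminus T)$ agree outside $J^*$. So (∗), applied with a single block, gives
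$$|x|_*\le\kappa\quad\Longrightarrow\quad|x|_*\le400\,\|Hx\|_*. \tag{5}$$

*Step 3: cluster the small syndromes.* This step resembles the clustering of approximate codewords in [ABN]. Let $\Sigma=\{\sigma:\|\sigma\|_*\le\Delta\}$. For $\sigma,\sigma'\in\Sigma$, write $\sigma\sim\sigma'$ if $\sigma+\sigma'=Hu$ for some $u$ with $|u|_*\le\kappa$.

By (5), any such $u$ has $|u|_*\le800\Delta\le\kappa/4$. Hence ∼ is an equivalence relation. Choose a representative $\bar\sigma$ of each class. For each $\sigma\in\Sigma$, choose $u_\sigma$ with $Hu_\sigma=\sigma+\bar\sigma$ and $|u_\sigma|_*\le\kappa/4$.

For a codeword $a$ of weight at most $W$, call $x\subseteq a$ *admissible* if $Hx\in\Sigma$. Define
$$L(a)=\{x+u_{Hx}:x\subseteq a\text{ is admissible}\}.$$
Each triple retained in Step 1 has the form required by Lemma 4: add $u_\sigma$ to all three parts of its canonical split.

*Step 4: the lists are short.* Choose a maximal sequence $x_1,\dots,x_j$ of admissible subsets of $a$ such that every nonempty subsum has $|\cdot|_*>\kappa/4$. We claim that $j\le D$.

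Otherwise, apply Lemma 12 to the span of $x_1\setminus T,\dots,x_{D+1}\setminus T$. This span has dimension $D+1$ and support of size at most $D\kappa$. We obtain a nonzero subspace whose support $S$ has a fine partition with at most $(D+1)\Delta$ loose checks outside $J^*$. By (∗),
$$|S|\le400(D+1)\Delta\le\kappa/4,$$
contradicting the choice of the sequence.

By maximality, every admissible $x$ is within $\kappa/4$, in $|\cdot|_*$, of one of at most $2^D$ subsums. Suppose $x$ and $x'$ are near the same subsum. Then $|x+x'|_*\le\kappa/2$, so $Hx\sim Hx'$. It follows that
$$(x+u_{Hx})+(x'+u_{Hx'})$$
is a codeword with $|\cdot|_*\le\kappa$. By (5), it lies in $C_T$. So (4) gives
$$|L(a)|\le2^{D+|T|/\kappa}\le2^{D^6}.$$
Lemma 4 now gives $\Lambda/2\le2^{1.5D^6}$. ∎

### 5.3 The graph

Take $G(C,\tau)$ with $\tau=D^{-5/6}/\kappa$. It has $n=|C|$ vertices, where $2^\kappa\le n\le2^m$.

By Lemma 11, the number of eigenvalues that are at least $1-D^{-1/2}\ge1-\varepsilon$ is at least
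$$2^\kappa\ge n^{D^{-48}}\ge n^{\varepsilon^{100}}.$$
By Lemmas 3 and 13, every nonempty set satisfies
$$1-\phi(S)\le e^{-D^{1/6}/2}+2^{2D^6}\sqrt{\mu(S)}.$$
This is at most ε whenever $\mu(S)\le\delta:=\varepsilon^22^{-4D^6-2}$. Letting $\kappa\to\infty$ proves Theorem 2. ∎

## References

- [ABN] A. Anshu, N. Breuckmann, C. Nirkhe. NLTS Hamiltonians from good quantum codes. STOC 2023.
- [ABS] S. Arora, B. Barak, D. Steurer. Subexponential algorithms for unique games and related problems. FOCS 2010.
- [BBH+] B. Barak, F. Brandão, A. Harrow, J. Kelner, D. Steurer, Y. Zhou. Hypercontractivity, sum-of-squares proofs, and their applications. arXiv:1205.4484.
- [BBK+] M. Bafna, B. Barak, P. Kothari, T. Schramm, D. Steurer. Playing unique games on certified small-set expanders. arXiv:2006.09969.
- [BGH+] B. Barak, P. Gopalan, J. Håstad, R. Meka, P. Raghavendra, D. Steurer. Making the long code shorter. arXiv:1111.0405.
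- [Bo] C. Borell. Geometric bounds on the Ornstein–Uhlenbeck velocity process. Z. Wahrsch. Verw. Gebiete 70, 1985.
- [E] J. Edmonds. Lehman's switching game and a theorem of Tutte and Nash-Williams. J. Res. Nat. Bur. Standards 69B, 1965.
- [GKM] V. Guruswami, P. Kothari, P. Manohar. Algorithms and certificates for Boolean CSP refutation: smoothed is no harder than random. STOC 2022.
- [KS] S. Khot, R. Saket. SDP integrality gaps with local ℓ₁-embeddability. FOCS 2009.
- [KV] S. Khot, N. Vishnoi. The unique games conjecture, integrality gap for cut problems and embeddability of negative type metrics into ℓ₁. FOCS 2005.
- [Li] Y. Li. A sharp higher-order Cheeger inequality. arXiv:2609.35369.
- [LM] A. Louis, K. Makarychev. Approximation algorithm for sparsest k-partitioning. arXiv:1306.4384.
- [MOO] E. Mossel, R. O'Donnell, K. Oleszkiewicz. Noise stability of functions with low influences: invariance and optimality. Ann. of Math. 171, 2010.
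- [NS] N. Nisan, M. Szegedy. On the degree of Boolean functions as real polynomials. Comput. Complexity 4, 1994.
- [O1] OpenAI. The Unique Games Theorem. Preprint, github.com/openai/math, 2026.
- [O2] OpenAI. Constant-factor hardness of uniform sparsest cut. Preprint, github.com/openai/math, 2026.
- [RS09] P. Raghavendra, D. Steurer. Integrality gaps for strong SDP relaxations of unique games. FOCS 2009.
- [RS10] P. Raghavendra, D. Steurer. Graph expansion and the unique games conjecture. STOC 2010.
- [RST10] P. Raghavendra, D. Steurer, P. Tetali. Approximations for the isoperimetric and spectral profile of graphs and related parameters. STOC 2010.
- [RST12] P. Raghavendra, D. Steurer, M. Tulsiani. Reductions between expansion problems. CCC 2012.
- [Sa] M. Sapir. The rapid decay property and centroids in groups. J. Topol. Anal. 7, 2015.
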